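\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Assumption}{Standing Assumption}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sat}{sat}
\allowdisplaybreaks

\begin{document}

\title{Front speeds and effective diffusivity\\ in three-dimensional cellular flows\\ with unequal strain rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a planar cellular flow of amplitude $A$, the effective diffusivity grows like $A^{1/2}$ and reaction fronts travel at a speed of order $A^{1/4}$. We find the corresponding laws for the three-dimensional Taylor--Green flows with strain rates $(a,1,-1-a)$, $0<a<1$, which describe non-square rectangular convection cells. Along the three axes, the effective diffusivity has exact orders
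\[
A^{\frac{a(1-a)}{2(1+a)}},\qquad A^{\frac{1-a}{2}},\qquad A^{\frac12}.
\]
In every direction, and for both ignition and positive reactions, the front speed is comparable to the square root of the effective diffusivity. Thus the exponents depend on the shape of the cell, and every number in $(0,1/4)$ occurs as a front speed exponent.
\end{abstract}

\section{Introduction}

Let $u$ be a smooth divergence-free vector field with mean zero on $\T^3=(\R/2\pi\Z)^3$. For a large amplitude $A$, consider the reaction-diffusion equation
\begin{equation}\label{RD}
\partial_tT+A\,u\cdot\nabla T=\Delta T+f(T),\qquad (t,x)\in\R\times\R^3 .
\end{equation}
A \emph{pulsating front} with speed $c$, in the direction of a unit vector $\omega$, is a solution $T(t,x)=U(x\cdot\omega-ct,x)\in[0,1]$, where $U(s,x)$ is periodic in $x$ and satisfies $U(-\infty,x)=1$, $U(+\infty,x)=0$ uniformly in $x$. We write $c^*_\omega(A)$ for the smallest speed of such a front. Without reaction, long-time spreading in the direction $\omega$ is measured by the \emph{effective diffusivity}
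\begin{equation}\label{cell}
D_\omega(A)=\frac1{|\T^3|}\int_{\T^3}|\nabla\Theta|^2dx,
\qquad A\,u\cdot\nabla\Theta=\Delta\Theta,\qquad \Theta-\omega\cdot x\ \text{ periodic}.
\end{equation}

How fast do these quantities grow with $A$ when $u$ is a cellular flow? In two dimensions the answer is known. In three dimensions the order of growth has, to our knowledge, remained open; see Remark \ref{R:lit}. We determine it in the following setting.

\begin{Assumption}\label{SA}\
\begin{enumerate}
\item[\textup{(i)}] For some $a\in(0,1)$ and $b=(b_1,b_2,b_3)=(a,1,-1-a)$,
\begin{equation}\label{flow}
u(x)=\big(b_1\sin x_1\cos x_2\cos x_3,\ b_2\cos x_1\sin x_2\cos x_3,\ b_3\cos x_1\cos x_2\sin x_3\big).
\end{equation}
\item[\textup{(ii)}] The reaction $f$ belongs to $C^{1,\epsilon}([0,1])$ for some $\epsilon>0$ and is nonincreasing near $1$. There is $T_0\in[0,1)$ such that $f=0$ on $[0,T_0]\cup\{1\}$ and $f>0$ on $(T_0,1)$.
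\end{enumerate}
\end{Assumption}

We use three classical facts about fronts. For the first two see \cite{Xin,BH,Z11}, and for the third see \cite{BHN}.
\begin{enumerate}
\item[(F1)] If $T_0>0$ (ignition reaction), fronts exist for exactly one speed $c^*_\omega(A)>0$. They are classical solutions and increase in $t$. If $T_0=0$ (positive reaction), fronts exist exactly for $c\ge c^*_\omega(A)>0$.
\item[(F2)] The speed $c^*_\omega(A)$ is nondecreasing with respect to $f$.
\item[(F3)] If $0<f(s)\le f'(0)s$ on $(0,1)$ (KPP reaction), then
\begin{equation}\label{KPP}
c^*_\omega(A)=\inf_{\lambda>0}\frac{f'(0)+k(-\lambda\omega)}{\lambda}.
\end{equation}
Here $k(p)$ is the unique number for which $\Delta\Psi-Au\cdot\nabla\Psi=k(p)\Psi$ has a solution $\Psi>0$ with $e^{-p\cdot x}\Psi$ periodic.
\end{enumerate}

\begin{Remark}\label{R:lit}
\textbf{1.} For planar cellular flows, the law $D_\omega(A)\asymp A^{1/2}$ goes back to Childress \cite{Ch}; proofs are given in \cite{FP,He,Ko}. The law $c^*_\omega(A)\asymp A^{1/4}$ was predicted by Audoly, Berestycki and Pomeau \cite{ABP}. After a lower bound by Kiselev and Ryzhik \cite{KR}, it was proved by Novikov and Ryzhik \cite{NR} for KPP reactions and by Zlato\v s \cite{Z11} for general ones. In fact $c^*_\omega\asymp\sqrt{D_\omega}$ for all planar periodic incompressible flows with mean zero \cite{RZ,Z11}. This general relation is not valid in three dimensions \cite{Z11}.

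\textbf{2.} The closest rigorous work is that of Ryzhik and Zlato\v s \cite{RZ}. They gave three-dimensional cellular flows in which the KPP speed tends to infinity, without determining its order. The limits of $c^*_\omega(A)/A$ and $D_\omega(A)/A^2$ found in \cite{Z10} hold in every dimension, but detect only maximal enhancement. On the numerical side, Shen, Xin and Zhou \cite{SXZ} fitted a front speed exponent close to $0.13$ in a three-dimensional cellular flow; see also \cite{LWXZ}. For hexagonal cells, Dykhne, Isichenko and Horton \cite{DIH} argued by scaling and simulation that horizontal transport is governed by thin tubes rather than by boundary layers, and predicted a logarithmic enhancement. Such tubes also govern the horizontal transport here.
\end{Remark}

\begin{Example}[Taylor--Green flows]
The fields \eqref{flow} with $b_1+b_2+b_3=0$ are those of Taylor and Green \cite{TG}. Translation by $\pi$ along an axis changes $u$ into $-u$. After such a translation, a permutation of the axes and a rescaling of $A$, Assumption \ref{SA}(i) covers every one of these fields for which $|b_1|,|b_2|,|b_3|$ are distinct.
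\end{Example}

\begin{Example}[Rectangular convection cells]\label{E:rect}
The standard convection cell with a rectangular planform is
\[
u=\big(W'\partial_1\Phi,\ W'\partial_2\Phi,\ (k_1^2+k_2^2)W\Phi\big),\qquad
\Phi=\cos(k_1x_1)\cos(k_2x_2),\quad W=\sin(k_3x_3).
\]
Suppose that $0<k_1<k_2$. In the variables $k_ix_i$, this field is a constant multiple of \eqref{flow} with $a=(k_1/k_2)^2$.
\end{Example}

To bound the speed from above, we use the viscous Hamilton--Jacobi equation satisfied by $v=\log\Psi$:
\begin{equation}\label{HJ}
\Delta v-Au\cdot\nabla v+|\nabla v|^2=k(p),\qquad v-p\cdot x\ \text{ periodic}.
\end{equation}
By convex duality, $k(p)$ is the value of an ergodic control problem in which a drift is added to $-Au$ at quadratic cost. We shall see that a control of bounded cost cannot concentrate its stationary density in the tubes. This is why the relation $c^*_\omega\asymp\sqrt{D_\omega}$ holds for the flows \eqref{flow}.

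\begin{Theorem}\label{T:main}
Let Assumption \ref{SA} hold, and set
\[
\gamma_1=\frac{a(1-a)}{2(1+a)},\qquad \gamma_2=\frac{1-a}2,\qquad \gamma_3=\frac12 .
\]
There are positive constants $A_0$ and $C$ depending only on $a$, and $C_f$ depending only on $a$ and $f$, such that for all $A\ge A_0$ and all unit vectors $\omega$,
\begin{gather}
C^{-1}\sum_{i=1}^3\omega_i^2A^{\gamma_i}\ \le\ D_\omega(A)\ \le\ C\sum_{i=1}^3\omega_i^2A^{\gamma_i},\label{mainD}\\
C_f^{-1}\sum_{i=1}^3|\omega_i|A^{\gamma_i/2}\ \le\ c^*_\omega(A)\ \le\ C_f\sum_{i=1}^3|\omega_i|A^{\gamma_i/2}.\label{mainc}
\end{gather}
\end{Theorem}

\begin{Remark}
We have $0<\gamma_1<\gamma_2<\gamma_3$, so the planar $A^{1/4}$ law fails in every horizontal direction ($\omega_3=0$) and holds in every other direction. As $a$ varies, $\gamma_2/2$ takes every value in $(0,1/4)$. The exponent $\gamma_1$ is not monotone in $a$ and is largest at $a=\sqrt2-1$. The endpoints $a=0$ and $a=1$ (the square cell) are not covered.
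\end{Remark}

\begin{Remark}
The form of $u$ enters only through Propositions \ref{P:drop}, \ref{P:trace} and \ref{P:test}. These statements do not involve the Laplacian, and rescaling the coordinate axes changes only the periods and the constants in them. The theorem therefore also holds for Example \ref{E:rect} in the original variables, with constants depending on $k_1,k_2,k_3$. For instance, if the planform is twice as long as it is wide, the front speeds along its length, along its width and in the vertical direction have orders $A^{3/80}$, $A^{3/16}$ and $A^{1/4}$.
\end{Remark}

\begin{Remark}
Several ingredients of the proof are known. Bounding the effective diffusivity by test functions follows \cite{FP,He}. The dual formula \eqref{dual} is the Donsker--Varadhan formula \cite{DV} at its optimizer. The balance between reaction and dissipation in Section \ref{S:lower} is used as in \cite{CKOR,KR}. Exponents depending on ratios of eigenvalues are familiar from noisy heteroclinic networks \cite{Ba}. Our main additional tool is the comparison of averages over boxes of varying shape in Section \ref{S:av}.
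\end{Remark}

\section{Averages over boxes}\label{S:av}

From now on, $C$ denotes a constant depending only on $a$, and $e_1,e_2,e_3$ is the standard basis. Put
\[
\delta=A^{-1/2},\qquad d_i=A^{\gamma_i},\qquad \psi=\delta^{1-a},\qquad s_0=\psi^{1/(1+a)} .
\]
Then $\delta\le\psi\le s_0\le1$ and
\begin{equation}\label{d}
d_1=s_0/\psi=s_0^{-a},\qquad d_2=1/\psi,\qquad d_3=1/\delta .
\end{equation}
We choose $A_0$ so that $2^{1/a}\delta\le\delta^{1/(1+a)}$ for $A\ge A_0$. In particular $\delta\le1/2$.

Write $X_i=\sin x_i$ and $J=\cos x_1\cos x_2\cos x_3$. For a function $w$ of $X=(X_1,X_2,X_3)$,
\begin{equation}\label{linear}
u\cdot\nabla\big[w(X)\big]=J\,(Bw)(X),\qquad B=\sum_{i=1}^3b_iX_i\partial_{X_i}.
\end{equation}
For $P\in\pi\Z^3$, the map $x\mapsto X$ is a diffeomorphism from $Q_P=P+(-\frac\pi2,\frac\pi2)^3$ onto $(-1,1)^3$. On $Q_P$ the function $J$ has constant sign, and $dX=|J|\,dx$. We work in the cube $Q=(-\pi,3\pi)^3$ and take $P\in\{0,\pi,2\pi\}^3$. Two such points $P$ and $P+\pi e_i$ are joined by the prism
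\[
\Pi_{P,i}=\{x:\ P_i<x_i<P_i+\pi,\ |x_j-P_j|<\pi/2\ \text{ for }j\ne i\}\subset Q .
\]

A \emph{box} is a triple $\ell\in(0,1]^3$. We associate with it
\[
V(\ell)=\ell_1\ell_2\ell_3,\qquad R_\ell=\{x\in Q:\ |X_i|\le\ell_i,\ i=1,2,3\},
\]
so that $|R_\ell|\le CV(\ell)$. A box is \emph{admissible} if $\ell\in[\delta,1]^3$ and $V(\ell)\ge\delta^2$.

Let $\eta=\frac12\,4^{-1/a}$. Fix an even smooth probability density $\phi^0$, supported in $[-\eta,\eta]$ and positive on $[-\eta/2,\eta/2]$. Fix also a smooth probability density $\phi^+$ supported in $[1/4,1/2]$, and let $\phi^-(s)=\phi^+(-s)$. Consider the kernels
\[
K^\tau_\ell(X)=\prod_{j=1}^3\frac1{\ell_j}\phi_j\Big(\frac{X_j}{\ell_j}\Big).
\]
The \emph{type} $\tau=0$ means that $\phi_j=\phi^0$ for all $j$. The type $\tau=(i,\pm)$ means that $\phi_i=\phi^\pm$ and $\phi_j=\phi^0$ for $j\ne i$. The corresponding average of a function $h$ near $P$ is
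\[
\av h^\tau_{P,\ell}=\int_{Q_P}h\,K^\tau_\ell(X)\,|J|\,dx .
\]

The first lemma describes three moves that change such an average by a controlled amount.

\begin{Lemma}\label{L:moves}
Let $h\in C^1(\overline Q)$, $q\in C^1(\overline Q;\R^3)$ and $g\in C(\overline Q)$ satisfy
\begin{equation}\label{transport}
A\,u\cdot\nabla h=\dv q+g .
\end{equation}
Write $\|g\|_1=\|g\|_{L^1(Q)}$ and
\begin{equation}\label{E}
E=\sup_{\ell\ \mathrm{admissible}}V(\ell)^{-1/2}\int_{R_\ell}\big(|\nabla h|+|q|\big)\,dx .
\end{equation}
Let $\ell$ be admissible and $V=V(\ell)$.
\begin{enumerate}
\item[\textup{(i)}] \textup{(Transport.)} If $\ell(t)=(e^{b_jt}\ell_j)_{j}$ is admissible, then
\[
\big|\av h^\tau_{P,\ell(t)}-\av h^\tau_{P,\ell}\big|\le C\frac{\delta}{\sqrt V}E+C\frac{|t|\delta^2}V\|g\|_1 .
\]
\item[\textup{(ii)}] \textup{(Diffusion.)} If $K^{\tau'}_{\ell'}$ and $K^\tau_\ell$ differ only in their $j$-th factor, and $\ell'_j\le\ell_j$, then
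\[
\big|\av h^{\tau'}_{P,\ell'}-\av h^\tau_{P,\ell}\big|\le C\frac{\ell_j}{\sqrt V}E .
\]
\item[\textup{(iii)}] \textup{(Crossing.)} If $\ell_i=1$ and $\tau=(i,\pm)$, where $\pm$ is the sign of $X_i$ on $\Pi_{P,i}$, then
\[
\big|\av h^\tau_{P+\pi e_i,\ell}-\av h^\tau_{P,\ell}\big|\le C\frac{\delta}{\sqrt V}E+C\frac{\delta^2}V\|g\|_1 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\dv u=0$, equation \eqref{transport} gives, for every $w\in C_c^\infty(Q)$,
\begin{equation}\label{weak}
\Big|\int h\,u\cdot\nabla w\,dx\Big|\le\delta^2\int\big(|q||\nabla w|+|g||w|\big)\,dx .
\end{equation}

(i) Along $s\mapsto\ell(s)$ the volume is constant and each side is monotone, so all intermediate boxes are admissible. The kernel $K_s=K^\tau_{\ell(s)}$ satisfies $\partial_sK_s=-BK_s$. By \eqref{linear},
\[
\frac d{ds}\av h^\tau_{P,\ell(s)}=\pm\int_{Q_P}h\,u\cdot\nabla[K_s(X)]\,dx .
\]
We have $|K_s|\le C/V$ and $|\nabla K_s|\le CV^{-1}\sum_j\ell_j(s)^{-1}$. By \eqref{weak}, the derivative is bounded in absolute value by
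\[
C\delta^2V^{-1/2}E\sum_j\ell_j(s)^{-1}+C\delta^2V^{-1}\|g\|_1 .
\]
Each $\ell_j(s)$ is a nonconstant exponential bounded below by $\delta$. The integral of its reciprocal is therefore at most $C/\delta$, which proves (i).

(ii) The two $j$-th factors are probability densities supported in $[-\ell_j/2,\ell_j/2]$. Hence the difference of the kernels is the $X_j$-derivative of a function bounded by $C\ell_j/V$ and supported where $|X_n|\le\ell_n/2$ for all $n$. On this set $|\partial_{X_j}h|\le2|\nabla h|$, and (ii) follows by integrating by parts in $X_j$.

(iii) Let $K=K^\tau_\ell$. For $X\in[-1,1]^3$ set
\[
w(X)=\int_0^1K\big(s^{b_1/b_i}X_1,\,s^{b_2/b_i}X_2,\,s^{b_3/b_i}X_3\big)\frac{ds}s .
\]
The integrand vanishes unless $s|X_i|\ge1/4$. Differentiating under the integral gives $Bw=b_iK$. Since $b_j/b_i\le1/a$, the function $w$ vanishes unless $|X_i|\ge1/4$ and $|X_j|\le4^{1/a}\eta\ell_j=\ell_j/2$ for $j\ne i$. Thus the restriction of $x\mapsto w(X)$ to $\Pi_{P,i}$ is smooth, and its support is a compact subset of $\Pi_{P,i}\cap R_\ell$. Moreover $|w|\le C/V$ and $|\nabla w|\le C/(\delta V)$. As $J$ has opposite signs on the two halves of the prism,
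\[
\int_{\Pi_{P,i}}h\,u\cdot\nabla[w(X)]\,dx=\pm b_i\big(\av h^\tau_{P+\pi e_i,\ell}-\av h^\tau_{P,\ell}\big).
\]
We conclude by \eqref{weak}.
\end{proof}

We call $\delta/\sqrt V$ the \emph{cost} of a transport or crossing move, and $\ell_j/\sqrt V$ the cost of a diffusion move. Every move can be reversed at the same cost. The lower bounds in Theorem \ref{T:main} come from cheap chains of moves across one period. Define
\[
\mu_i(h)=\av h^{(i,+)}_{0,(1,1,\delta)} .
\]

\begin{Proposition}\label{P:drop}
Let $h,q,g$ be as in Lemma \ref{L:moves}. For $i=1,2,3$, with all norms taken on $Q$,
\begin{gather}
\big|\mu_i\big(h(\cdot+2\pi e_i)\big)-\mu_i(h)\big|\le Cd_i^{-1/2}\big(\|\nabla h\|_2+\|q\|_2+\|g\|_1\big),\label{drop}\\
\|h-\mu_i(h)\|_1\le C\|\nabla h\|_2 .\label{poinc}
\end{gather}
\end{Proposition}

\begin{proof}
The probability density defining $\mu_i$ is bounded by $C/\delta$ and supported in $\{|x_3|\le\delta\}$. Let $\bar h$ be the mean of $h$ on $Q$. The trace inequality on horizontal planes gives $|\mu_i(h)-\bar h|\le C\|h-\bar h\|_{W^{1,1}(Q)}$, and \eqref{poinc} follows from the Poincar\'e inequality. We turn to \eqref{drop}.

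\medskip
\textbf{Step 1: from a tube to a layer.} Let $\psi\le s\le1$ and $\delta\le r\le\delta^{1/(1+a)}$. We claim that, for any fixed $P$ and $\tau$, there is a chain
\begin{equation}\label{chain}
(sr^a,r,1)\ \longleftrightarrow\ (s,1,\delta)\qquad\text{of total cost at most }C(\psi/s)^{1/2},
\end{equation}
in which all volumes are at least $s\delta^{1+a}$ and the total transport time is at most $\log(1/\delta)$.

The initial volume is $V_0=sr^{1+a}\in[s\delta^{1+a},s\delta]$. Transport the box forward until $\ell_3=\delta$. Then repeatedly double $\ell_3$ and transport until $\ell_3=\delta$ again. At the last repetition, multiply $\ell_3$ by the factor in $[1,2]$ that makes the volume exactly $s\delta$. All these moves preserve the relation $\ell_1=s\ell_2^a$, so the chain ends at $(s,1,\delta)$. The side $\ell_2$ increases from $r$ to $1$, which gives the bound on the transport time. All boxes are admissible because $s\delta^a\ge\delta$. The total cost is at most
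\[
C\sum_{n\ge0}\delta(2^nV_0)^{-1/2}\le C\delta(s\delta^{1+a})^{-1/2}=C(\psi/s)^{1/2}.
\]

\medskip
\textbf{Step 2: changing the sign of the type.} For each $i$ we join a box of type $0$ to the box $(1,1,\delta)$ of either type $(i,\pm)$, at cost at most $Cd_i^{-1/2}$.

For $i=3$, start from $(1,1,\delta)$ and change the type to $(3,\pm)$. The cost is $\delta^{1/2}=d_3^{-1/2}$.

For $i=2$, start from $(\delta^a,\delta,1)$ and change the type to $(2,\pm)$. The cost is $\psi^{1/2}=d_2^{-1/2}$. Then use \eqref{chain} with $s=1$ and $r=\delta$.

For $i=1$, start from $(\psi,s_0,1)$ and change the type to $(1,\pm)$. Transport this box to $(s_0,1,\psi)$, and shrink the third side to obtain $(s_0,1,\delta)$. Each of these three moves costs at most $(\psi/s_0)^{1/2}=d_1^{-1/2}$. Next, let $s_0\le s\le s'\le\min(2s,1)$ and put $r=(s'/s)^{1/a}\delta$. By the choice of $A_0$ we have $r\le\delta^{1/(1+a)}$. Two uses of \eqref{chain}, with one diffusion move between them, give
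\[
(s,1,\delta)\ \longleftrightarrow\ (sr^a,r,1)=(s'\delta^a,r,1)\ \longleftrightarrow\ (s'\delta^a,\delta,1)\ \longleftrightarrow\ (s',1,\delta)
\]
at cost at most $C(\psi/s)^{1/2}$. We repeat this for $s=s_0,2s_0,4s_0,\dots$ until we reach $(1,1,\delta)$. The costs form a geometric series, with sum at most $C(\psi/s_0)^{1/2}=Cd_1^{-1/2}$.

\medskip
\textbf{Step 3: crossing a period.} By Step 2, we can switch between the types $(i,+)$ and $(i,-)$ of the box $(1,1,\delta)$ at any $P$. For $i=1,2$, Lemma \ref{L:moves}(iii) applies directly to this box. For $i=3$, we transport it to $(\delta^{a/(1+a)},\delta^{1/(1+a)},1)$, cross, and transport it back. In either case the cost is at most $C\delta^{1/2}\le Cd_i^{-1/2}$.

Now cross from $0$ to $\pi e_i$ with type $(i,+)$, switch to $(i,-)$, cross to $2\pi e_i$, and switch back to $(i,+)$. This chain joins $\mu_i(h)$ to $\mu_i(h(\cdot+2\pi e_i))$, and its total cost is at most $Cd_i^{-1/2}$. By \eqref{d}, all its volumes are at least $\delta^2d_i$. Its total transport time is at most $C\log^2A$. Lemma \ref{L:moves} therefore bounds the left side of \eqref{drop} by
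\[
Cd_i^{-1/2}E+Cd_i^{-1}(\log A)^2\|g\|_1 .
\]
Finally, $E\le C(\|\nabla h\|_2+\|q\|_2)$ by the Cauchy--Schwarz inequality, and $(\log A)^2\le Cd_i^{1/2}$ because $\gamma_i>0$.
\end{proof}

The next estimate will be applied to the stationary density of the controlled diffusion. A bound on $\sqrt m$ in $H^1$ alone would not give it, since lines have zero capacity in $\R^3$.

\begin{Proposition}\label{P:trace}
Let $m>0$ and $q$ be smooth and periodic, with $A\,u\cdot\nabla m=\dv q$. Set
\begin{equation}\label{N}
N=\int_{\T^3}\Big(m+\frac{|\nabla m|^2+|q|^2}{m}\Big)dx .
\end{equation}
Then $\int_{R_\ell}m\,dx\le CN\,V(\ell)$ for every admissible box $\ell$.
\end{Proposition}

\begin{proof}
Let $M$ be the supremum of $V(\ell)^{-1}\int_{R_\ell}m$ over admissible boxes; it is finite. Define $E$ by \eqref{E} with $h=m$. By the Cauchy--Schwarz inequality, $E\le C\sqrt{MN}$. It is therefore enough to prove
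\begin{equation}\label{self}
M\le C(N+E).
\end{equation}

\textbf{Step 1: smooth averages.} We show that
\begin{equation}\label{smooth}
\av m^0_{P,\ell}\le C(N+E)\qquad\text{for every $P$ and every admissible }\ell .
\end{equation}
This is clear if $V=V(\ell)\ge1/4$, so suppose that $V<1/4$. The times at which $\ell(t)$ is admissible form a compact interval $[t_-,t_+]$. We claim that at one of its endpoints some side is at most
\[
\max\big(\delta,V^{(1+a)/(2+a)}\big)\le1/2 .
\]
There is nothing to prove if a side equals $\delta$ at an endpoint. Otherwise $\ell_3(t_-)=1$, and $\ell_n(t_+)=1$ for some $n\in\{1,2\}$. Let $j$ be the other index in $\{1,2\}$ and let $S=t_+-t_-$. Then
\[
\ell_3(t_+)=e^{-(1+a)S},\qquad \ell_j(t_-)=V/\ell_n(t_-)=Ve^{b_nS}\le Ve^S .
\]
The smaller of these two numbers is at most $V^{(1+a)/(2+a)}$, as claimed.

Transport the box to that endpoint and double that side. The result is an admissible box of volume $2V$, reached at cost at most
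\[
C\big(\delta V^{-1/2}+V^{a/(4+2a)}\big).
\]
Repeat until the volume is at least $1/4$. The successive volumes form a geometric sequence in $[\delta^2,1]$, so the total cost is bounded by $C$. Lemma \ref{L:moves} with $g=0$ now gives \eqref{smooth}.

\medskip
\textbf{Step 2: the sets $R_\ell$.} Let $\ell$ be admissible, and let $\varepsilon\in(0,\eta/2]$ be a constant, depending only on $a$, to be fixed below. There are three cases.

Suppose first that two sides exceed $\varepsilon$. The integral of $m$ over any coordinate section of $Q$ is at most $C\|m\|_{W^{1,1}(\T^3)}\le CN$. Hence $\int_{R_\ell}m\le CNV(\ell)$.

Suppose next that all sides are at most $\eta/2$. Then $\ell'=2\ell/\eta$ is admissible, and $K^0_{\ell'}(X)|J|\ge1/(CV(\ell))$ on $R_\ell$. By \eqref{smooth} and periodicity, $\int_{R_\ell}m\le C(N+E)V(\ell)$.

In the remaining case, $\ell_i>\eta/2$ for one index $i$, and $\ell_j\le\varepsilon$ for $j\ne i$. We may assume that $\ell_i=1$. Fix a prism $\Pi_{P,i}$. Choose $\chi\in C_c^\infty(P_i,P_i+\pi)$, supported where $|X_i|\ge\eta/4$, with $\chi'=1$ where $|X_i|\ge\eta/2$. On the prism define
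\[
w=\chi(x_i)\,\varphi,\qquad \varphi=\prod_{j\ne i}\phi^0\Big(\frac{X_j|X_i|^{-b_j/b_i}}{L\ell_j}\Big).
\]
Take the constant $L$ so large that $\varphi\ge1/C$ on $R_\ell\cap\{|X_i|\ge\eta/2\}$. There is then a constant $L'\ge1$ such that $|X_j|\le L'\ell_j$, $j\ne i$, on the support of $w$. Set $\varepsilon=\eta/(2L')$. With this choice $w\in C_c^\infty(\Pi_{P,i})$ and $|\nabla w|\le C/\delta$. The box $\ell'$ given by $\ell'_i=1$ and $\ell'_j=\ell_j/\varepsilon$ is admissible, and $R_{\ell'}$ contains the support of $w$.

Since $B\varphi=0$, we have
\[
u\cdot\nabla w=b_iX_i\Big(\prod_{j\ne i}\cos x_j\Big)\chi'(x_i)\,\varphi .
\]
On the middle part $\{|X_i|\ge\eta/2\}$ of the prism, this function has one sign, and its absolute value is at least $1/C$ at points of $R_\ell$. On the rest of the prism it is bounded by $C$ and supported in
\[
R'=\{x\in Q:\ |X_i|\le\eta/2,\ |X_j|\le L'\ell_j\text{ for }j\ne i\}.
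\]
We apply \eqref{weak}, sum over the prisms and use periodicity to get
\[
\int_{R_\ell}m\le C\int_{R'}m+C\delta\int_{R_{\ell'}}|q|
\le CV(\ell)\max_P\av m^0_{P,\ell'}+C\delta\sqrt{V(\ell)}\,E .
\]
By \eqref{smooth} and $\delta\le\sqrt{V(\ell)}$, this is at most $C(N+E)V(\ell)$. This proves \eqref{self}.
\end{proof}

\section{Growth laws}

We now prove Theorem \ref{T:main}. For $p\in\R^3$ write $d(p)=\sum_id_ip_i^2$. The two assertions to be proved are $D_\omega(A)\asymp d(\omega)$ and $c^*_\omega(A)\asymp\sqrt{d(\omega)}$.

\subsection{Approximate first integrals}

\begin{Proposition}\label{P:test}
For every $p\in\R^3$ there are a Lipschitz function $\theta$, with $\theta-p\cdot x$ periodic, and a bounded periodic vector field $F$, such that $A\,u\cdot\nabla\theta=\dv F$ in distributions and
\begin{equation}\label{test}
\int_{\T^3}m\big(|\nabla\theta|^2+|F|^2\big)dx\le C\,d(p)\,N
\end{equation}
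whenever $m$, $q$ and $N$ are as in Proposition \ref{P:trace}.
\end{Proposition}

\begin{proof}
By linearity it suffices to treat $p=e_i$. We shall find a Lipschitz function $H$ on $[-1,1]^3$ with $H=\pm1$ on $\{X_i=\pm1\}$, an index $j$, and a bounded function $G$, Lipschitz in $X_j$, such that
\begin{equation}\label{BH}
BH=\delta^2\,\partial_{X_j}G\qquad\text{a.e.}
\end{equation}
If $j=i$, we also require $G=0$ on $\{X_i=\pm1\}$. For $n\in\Z$ and $|x_i-n\pi|\le\pi/2$, set
\[
\theta(x)=n\pi+(-1)^n\frac\pi2H(X),\qquad
F(x)=(-1)^n\frac\pi2\Big(\prod_{l\ne j}\cos x_l\Big)G(X)\,e_j .
\]
The pieces of $\theta$ agree on their common boundaries, and $\theta-x_i$ is periodic. The field $F$ is periodic and Lipschitz in $x_j$. Equations \eqref{linear} and \eqref{BH} give $Au\cdot\nabla\theta=\dv F$.

By Proposition \ref{P:trace}, estimate \eqref{test} follows once we find finitely many admissible boxes $\ell$ and weights $\alpha_\ell\ge0$ such that
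\begin{equation}\label{cover}
(|\nabla H|^2+G^2)(X)\le C\sum_\ell\alpha_\ell\mathbf 1_{R_\ell}(x)\quad\text{a.e. in }Q,
\qquad\sum_\ell\alpha_\ell V(\ell)\le Cd_i .
\end{equation}
Below, $\sat(s)=\max(-1,\min(1,s))$, and a dyadic number is an element of $\{1,\frac12,\frac14,\dots\}$.

\medskip
\textbf{Case $i=3$.} Take $j=3$ and
\[
H=\sat(X_3/\delta),\qquad G=b_3\frac{X_3^2-\delta^2}{2\delta^3}\mathbf 1_{\{|X_3|<\delta\}} .
\]
Then \eqref{BH} holds, and so does \eqref{cover} with the single box $(1,1,\delta)$ and the weight $\delta^{-2}$.

\medskip
\textbf{Case $i=2$.} Take $j=2$, $\sigma=\max(\delta,|X_1|^{1/a})$ and
\[
H=\sat(X_2/\sigma),\qquad G=\frac{X_2^2-\delta^2}{2\delta^3}\mathbf 1_{\{|X_2|<\delta,\ |X_1|<\delta^a\}} .
\]
Identity \eqref{BH} holds because $B(X_2|X_1|^{-1/a})=0$. Moreover $|\nabla H|+|G|\le C\sigma^{-1}\mathbf 1_{\{|X_2|\le\sigma\}}$. We use the admissible boxes $(r^a,r,1)$, with $r\ge\delta$ dyadic, and the weights $r^{-2}$. Then \eqref{cover} holds, since $\sum_rr^{a-1}\le C\delta^{a-1}=Cd_2$.

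\medskip
\textbf{Case $i=1$.} Take $j=2$ and $\beta=1/(1+a)$. For $X\in\R^3$ with $X_2\ne0$, put
\[
\sigma(X_2,X_3)=|X_2|^a\max\big(s_0,|X_2||X_3|^\beta\big),\qquad H_0=\sat(4X_1/\sigma).
\]
The bounded function $H_0$ is invariant under the maps $X\mapsto(e^{b_lt}X_l)_l$, so $BH_0=0$ in distributions. Let $\phi_\delta(y)=\delta^{-1}\phi^0(y/\delta)$, let $*$ denote convolution in $X_2$, and define
\[
H=\phi_\delta*H_0,\qquad G=\delta^{-2}\,(y\phi_\delta)*H_0 .
\]
Since $\sigma\le4$ for $|X_2|\le2$ and $|X_3|\le1$, we have $H=\pm1$ on $\{X_1=\pm1\}$. The convolution commutes with $X_1\partial_{X_1}$ and $X_3\partial_{X_3}$. Therefore
\[
BH=X_2\partial_{X_2}(\phi_\delta*H_0)-\phi_\delta*(X_2\partial_{X_2}H_0)=\partial_{X_2}\big[(y\phi_\delta)*H_0\big],
\]
which is \eqref{BH}.

For $X\in[-1,1]^3$ set
\[
Y=\max(|X_2|,\delta),\qquad \zeta(r)=\min\big(1,(s_0/r)^{1+a}\big),\qquad
Z=\max\big(|X_3|,\zeta(Y)\big),\qquad\bar\sigma=\sigma(Y,X_3).
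\]
The convolutions involve only points $(X_1,y,X_3)$ with $|y-X_2|\le\delta/2$. At such points $|y|\le2Y$ and $\sigma(y,X_3)\le4\bar\sigma$. Hence $\nabla H$ and $G$ vanish where $|X_1|>\bar\sigma$. We claim that
\begin{equation}\label{derH}
|\partial_{X_1}H|\le C/\bar\sigma,\qquad|\partial_{X_2}H|+|G|\le C/Y,\qquad|\partial_{X_3}H|\le C/Z .
\end{equation}

For the first bound we use $|\partial_{X_1}H_0|\le4/\sigma$. If $|X_2|\ge\delta$, then $\sigma(y,X_3)\ge\bar\sigma/4$. If $|X_2|<\delta$, then $\bar\sigma=s_0\delta^a$, and we integrate $1/\sigma(y,X_3)\le s_0^{-1}|y|^{-a}$ against the kernel, using $a<1$.

For the second bound, note that the kernels $\phi_\delta'$ and $\delta^{-2}y\phi_\delta$ have integral zero and $L^1$ norm at most $C/\delta$. The oscillation of $H_0$ over $|y-X_2|\le\delta/2$ is at most $C\delta/Y$. This follows from $|H_0|\le1$ when $|X_2|<\delta$, and from $|\partial_yH_0|\le2/|y|$ otherwise.

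For the third bound, $|\partial_{X_3}H_0|\le1/|X_3|$, and this derivative vanishes unless $|y||X_3|^\beta\ge s_0$. That condition implies $|X_3|\ge\zeta(Y)/4$. This proves \eqref{derH}, and in particular $H$ is Lipschitz.

Now consider the boxes and weights
\[
\ell=(\xi,r,z),\qquad\xi=\sigma(r,z),\qquad\alpha_\ell=\xi^{-2}+r^{-2}+z^{-2},
\]
where $r\ge\delta$ and $z\ge\zeta(r)$ are dyadic. These boxes are admissible, since
\[
1\ge\xi\ge s_0\delta^a\ge\delta,\qquad z\ge\psi\ge\delta,\qquad
V(\ell)\ge s_0\min(r,s_0)^{1+a}\ge s_0\delta^{1+a}\ge\delta^2 .
\]
Given $X$, round $Y$ and $Z$ up to dyadic numbers $r$ and $z$. Then $z\ge\zeta(r)$. Also $\sigma(Y,Z)=\bar\sigma$, so $\bar\sigma\le\xi\le C\bar\sigma$. The pointwise bound in \eqref{cover} thus follows from \eqref{derH}. It remains to sum
\[
\alpha_\ell V(\ell)=\frac{rz}\xi+\frac{\xi z}r+\frac{\xi r}z .
\]
If $r\le s_0$, then $z=1$ and $\xi=s_0r^a$. By \eqref{d}, these boxes contribute
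\[
\sum_{\delta\le r\le s_0}\big(s_0^{-1}r^{1-a}+s_0r^{a-1}+s_0r^{1+a}\big)\le C\big(s_0^{-a}+s_0/\psi+1\big)\le Cd_1 .
\]
If $r>s_0$, then $z\ge(s_0/r)^{1+a}$ and $\xi=r^{1+a}z^\beta$. Since $(1+a)(1-\beta)=a$, these boxes contribute
\[
\sum_{r>s_0}\sum_z\big(r^{-a}z^{1-\beta}+r^az^{1+\beta}+r^{2+a}z^{\beta-1}\big)
\le C\sum_{r>s_0}\big(r^{-a}+r^a+s_0^{-a}r^{2+2a}\big)\le Cd_1 .
\]
This completes the proof of \eqref{cover}.
\end{proof}

\subsection{The effective diffusivity}

\begin{proof}[Proof of \eqref{mainD}]
Let $\Theta$ solve \eqref{cell}. Apply \eqref{drop} with $h=\Theta$, $q=\nabla\Theta$ and $g=0$. Since $\Theta(\cdot+2\pi e_i)=\Theta+2\pi\omega_i$, we obtain
\[
2\pi|\omega_i|\le Cd_i^{-1/2}D_\omega(A)^{1/2},\qquad i=1,2,3,
\]
which is the lower bound.

For the upper bound, take $\theta$ and $F$ from Proposition \ref{P:test} with $p=\omega$. The function $w=\Theta-\theta$ is periodic. Testing \eqref{cell} against $w$ and using $\int_{\T^3}w\,u\cdot\nabla w=0$, we find
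\[
\int_{\T^3}|\nabla w|^2=\int_{\T^3}(F-\nabla\theta)\cdot\nabla w .
\]
Hence $\|\nabla\Theta\|_2\le2\|\nabla\theta\|_2+\|F\|_2$ on $\T^3$. Estimate \eqref{test} with $m=1$ and $q=0$ gives $D_\omega(A)\le Cd(\omega)$.
\end{proof}

\subsection{From the viscous Hamilton--Jacobi equation to the upper speed bound}

\begin{Proposition}\label{P:k}
There is a constant $C_0$, depending only on $a$, such that $k(p)\le2C_0\,d(p)$ whenever $d(p)\le1/(16C_0)$.
\end{Proposition}

\begin{proof}
Let $\Psi=e^v$ be as in (F3). The adjoint problem has the same principal eigenvalue. Thus there is $\Psi^*=e^{v^*}$, with $v^*+p\cdot x$ periodic, such that
\begin{equation}\label{HJ*}
\Delta v^*+Au\cdot\nabla v^*+|\nabla v^*|^2=k(p).
\end{equation}
The functions $m=\Psi\Psi^*$ and $q=m(\nabla v-\nabla v^*)$ are periodic, and we normalize $\int_{\T^3}m=1$. The two eigenvalue equations give
\[
Au\cdot\nabla m=\Psi^*\Delta\Psi-\Psi\Delta\Psi^*=\dv q .
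\]
Hence $\mathcal J=q-Aum$ is divergence-free. Multiply \eqref{HJ} and \eqref{HJ*} by $m$ and integrate over $\T^3$. Using $\nabla m=m(\nabla v+\nabla v^*)$, we get
\[
k(p)=\int\mathcal J\cdot\nabla v-\int m|\nabla v|^2,\qquad
k(p)=-\int\mathcal J\cdot\nabla v^*-\int m|\nabla v^*|^2 .
\]
In both identities the first term on the right equals $\int\mathcal J\cdot p$. Their average is the dual formula
\begin{equation}\label{dual}
k(p)=\int\mathcal J\cdot p\,dx-I,\qquad I=\int\frac{|q|^2+|\nabla m|^2}{4m}\,dx .
\end{equation}
Note that $N=1+4I$ in \eqref{N}. Let $\theta$ and $F$ be given by Proposition \ref{P:test}, and let $C_0$ be the constant in \eqref{test}. Then
\begin{align*}
\int\mathcal J\cdot p=\int\mathcal J\cdot\nabla\theta&=\int\big(q\cdot\nabla\theta+F\cdot\nabla m\big)\\
&\le2\sqrt I\,\big(C_0\,d(p)(1+4I)\big)^{1/2}\le\frac I2+2C_0\,d(p)(1+4I).
\end{align*}
If $d(p)\le1/(16C_0)$, the right side is at most $I+2C_0d(p)$. The claim follows from \eqref{dual}.
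\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{mainc}]
Since $f$ is Lipschitz and vanishes at $0$ and $1$, there is $\rho>0$ with $f(s)\le\rho s(1-s)$ on $[0,1]$. Apply (F2), and then \eqref{KPP} with $\lambda=(16C_0\,d(\omega))^{-1/2}$. Proposition \ref{P:k} gives
\[
c^*_\omega(A)\le\big(\rho+\tfrac18\big)\sqrt{16C_0\,d(\omega)} .\qedhere
\]
\end{proof}

\subsection{The lower speed bound}\label{S:lower}

\begin{proof}[Proof of the lower bound in \eqref{mainc}]
By (F2), after cutting $f$ off near $0$ if necessary, we may assume that $T_0>0$. Let $T(t,x)=U(x\cdot\omega-ct,x)$ be the front from (F1), with $c=c^*_\omega(A)$.

\medskip
\textbf{Step 1: integral bounds.} With $\mathcal D=\omega\partial_s+\nabla_x$, the profile satisfies, in distributions,
\[
-c\,\partial_sU+Au\cdot\mathcal DU=\mathcal D\cdot\mathcal DU+f(U)\qquad\text{on }\R\times\T^3 .
\]
Test this equation with $\chi(s/R)$, where $\chi\in C_c^\infty(\R)$ is even, nonincreasing on $\R_+$ and equal to $1$ near $0$. Let $R\to\infty$. The limits of $U$ at $\pm\infty$ and the condition $\int_{\T^3}u=0$ give $\iint f(U)=c|\T^3|$. The same argument applied to the equation for $U^2/2$ gives
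\[
\iint\big(Uf(U)-|\mathcal DU|^2\big)=\frac c2|\T^3| ,
\]
so that $\iint|\mathcal DU|^2\le c|\T^3|/2$. Return to the variable $t$ at fixed $x$. Since also $\partial_tT\ge0$ and $\int_\R\partial_tT\,dt=1$, we obtain
\begin{equation}\label{energy}
\int_\R\big(\|\nabla T\|_2^2+\|f(T)\|_1+\|\partial_tT\|_1\big)\,dt\le3|Q| .
\end{equation}
Here and below, norms are taken on $Q$ at time $t$.

\medskip
\textbf{Step 2: the time needed to cross a period.} Fix $i$ and set
\[
y(t)=\mu_i(T(t,\cdot)),\qquad t_i=2\pi\omega_i/c,\qquad
\mathcal E(t)=\|\nabla T\|_2+\|f(T)\|_1+\|\partial_tT\|_1 .
\]
The function $y$ increases from $0$ to $1$, and $T(t,x+2\pi e_i)=T(t-t_i,x)$. Apply Proposition \ref{P:drop} with $h=T(t,\cdot)$, $q=\nabla T$ and $g=f(T)-\partial_tT$. It gives
\begin{equation}\label{y}
|y(t)-y(t-t_i)|\le Cd_i^{-1/2}\mathcal E(t),\qquad\|T(t,\cdot)-y(t)\|_1\le C\mathcal E(t).
\end{equation}
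Fix numbers $T_0<T_1<T_2<1$ and let $\Gamma(s)=\max(T_1,\min(T_2,s))$. Then
\begin{equation}\label{shift}
\int_\R\big|\Gamma(y(t))-\Gamma(y(t-t_i))\big|\,dt=(T_2-T_1)|t_i| .
\end{equation}

Let $\Sigma$ be the set of times at which this integrand is nonzero. For $t\in\Sigma$, some $y_*\in[T_1,T_2]$ lies between $y(t)$ and $y(t-t_i)$. By \eqref{y}, $\|T(t,\cdot)-y_*\|_1\le C\mathcal E(t)$. Consequently
\[
0<|Q|\min_{[T_1,T_2]}f\le|Q|f(y_*)\le\|f(T)\|_1+\|f'\|_\infty\|T-y_*\|_1\le C_f\,\mathcal E(t).
\]
Thus $\mathcal E\ge\kappa$ on $\Sigma$, for some $\kappa>0$ depending only on $a$ and $f$. Since $\|\nabla T\|_2\le\kappa/2+\|\nabla T\|_2^2/(2\kappa)$, it follows that
\[
\mathcal E(t)\le C_f\big(\|\nabla T\|_2^2+\|f(T)\|_1+\|\partial_tT\|_1\big),\qquad t\in\Sigma .
\]
By \eqref{energy}, $\int_\Sigma\mathcal E\,dt\le C_f$. Combining this with \eqref{y} and \eqref{shift}, we find $|t_i|\le C_fd_i^{-1/2}$, that is,
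\[
c^*_\omega(A)\ge C_f^{-1}|\omega_i|\,d_i^{1/2},\qquad i=1,2,3 .
\]
This completes the proof of Theorem \ref{T:main}.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{ABP} B. Audoly, H. Berestycki and Y. Pomeau. R\'eaction diffusion en \'ecoulement stationnaire rapide. \emph{C. R. Acad. Sci. Paris S\'er. IIb}, 328:255--262, 2000.

\bibitem{Ba} Y. Bakhtin. Noisy heteroclinic networks. \emph{Probab. Theory Related Fields}, 150:1--42, 2011.

\bibitem{BH} H. Berestycki and F. Hamel. Front propagation in periodic excitable media. \emph{Comm. Pure Appl. Math.}, 55:949--1032, 2002.

\bibitem{BHN} H. Berestycki, F. Hamel and N. Nadirashvili. The speed of propagation for KPP type problems. I. Periodic framework. \emph{J. Eur. Math. Soc.}, 7:173--213, 2005.

\bibitem{Ch} S. Childress. Alpha-effect in flux ropes and sheets. \emph{Phys. Earth Planet. Inter.}, 20:172--180, 1979.

\bibitem{CKOR} P. Constantin, A. Kiselev, A. Oberman and L. Ryzhik. Bulk burning rate in passive-reactive diffusion. \emph{Arch. Ration. Mech. Anal.}, 154:53--91, 2000.

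\bibitem{DV} M. D. Donsker and S. R. S. Varadhan. On a variational formula for the principal eigenvalue for operators with maximum principle. \emph{Proc. Nat. Acad. Sci. USA}, 72:780--783, 1975.

\bibitem{DIH} A. M. Dykhne, M. B. Isichenko and W. Horton. Diffusion in laminar Rayleigh--B\'enard convection: boundary layers versus boundary tubes. \emph{Phys. Fluids}, 6:2345--2351, 1994.

\bibitem{FP} A. Fannjiang and G. Papanicolaou. Convection enhanced diffusion for periodic flows. \emph{SIAM J. Appl. Math.}, 54:333--408, 1994.

\bibitem{He} S. Heinze. Diffusion-advection in cellular flows with large Peclet numbers. \emph{Arch. Ration. Mech. Anal.}, 168:329--342, 2003.

\bibitem{KR} A. Kiselev and L. Ryzhik. Enhancement of the traveling front speeds in reaction-diffusion equations with advection. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 18:309--358, 2001.

\bibitem{Ko} L. Koralov. Random perturbations of 2-dimensional Hamiltonian flows. \emph{Probab. Theory Related Fields}, 129:37--62, 2004.

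\bibitem{LWXZ} J. Lyu, Z. Wang, J. Xin and Z. Zhang. A convergent interacting particle method and computation of KPP front speeds in chaotic flows. arXiv:2103.14796, 2021.

\bibitem{NR} A. Novikov and L. Ryzhik. Boundary layers and KPP fronts in a cellular flow. \emph{Arch. Ration. Mech. Anal.}, 184:23--48, 2007.

\bibitem{RZ} L. Ryzhik and A. Zlato\v s. KPP pulsating front speed-up by flows. \emph{Commun. Math. Sci.}, 5:575--593, 2007.

\bibitem{SXZ} L. Shen, J. Xin and A. Zhou. Finite element computation of KPP front speeds in 3D cellular and ABC flows. \emph{Math. Model. Nat. Phenom.}, 8(3):182--197, 2013.

\bibitem{TG} G. I. Taylor and A. E. Green. Mechanism of the production of small eddies from large ones. \emph{Proc. Roy. Soc. London Ser. A}, 158:499--521, 1937.

\bibitem{Xin} J. Xin. Existence of planar flame fronts in convective-diffusive periodic media. \emph{Arch. Ration. Mech. Anal.}, 121:205--233, 1992.

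\bibitem{Z10} A. Zlato\v s. Sharp asymptotics for KPP pulsating front speed-up and diffusion enhancement by flows. \emph{Arch. Ration. Mech. Anal.}, 195:441--453, 2010.

\bibitem{Z11} A. Zlato\v s. Reaction-diffusion front speed enhancement by flows. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 28:711--726, 2011.

\end{thebibliography}

\end{document}
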